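# The gradient expansion of the kinetic energy functional and its relation with closed Fermi orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lowest kinetic energy of fermions with a prescribed density is the central object of orbital-free density functional theory. Since the work of Kirzhnits in 1957, it has been expected that for slowly varying densities in three dimensions it equals the Thomas–Fermi energy plus $1/9$ of the von Weizsäcker energy, up to smaller terms. The known error bounds are too large to detect this correction. We prove the expansion, in every dimension $d\ge2$, for regular densities whose closed orbits at the Fermi level have measure zero, and we show that it can fail without this condition. With no condition on the orbits, we prove that the three-dimensional correction lies asymptotically between $1/27$ and $4/9$ of the von Weizsäcker energy. The proof adapts a scheme introduced by Garriz-Molina, González-Sanz and Mordant for quadratically regularized optimal transport.

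## 1 Introduction and main result

The idea of computing the kinetic energy of many electrons from their density alone goes back a century, to Thomas and Fermi. Its exact form, due to Lieb (1983), is a variational problem with a prescribed marginal. For an integrable $\rho\ge0$ on $\mathbb R^d$,
$$T(\rho)=\inf\{\operatorname{Tr}(-\Delta)\gamma:\ 0\le\gamma\le1,\ \rho_\gamma=\rho\},\tag{1.1}$$
where $\gamma$ is a trace-class operator on $L^2(\mathbb R^d)$ with density $\rho_\gamma(x)=\gamma(x,x)$. The constraint $\gamma\le1$ is the Pauli principle. We ignore spin, since $q$ spin states give the functional $qT(\rho/q)$.

The two classical approximations of $T$ are the Thomas–Fermi energy $\int e(\rho)$ and the von Weizsäcker energy $W(\rho)$, where
$$e(\rho)=\frac{d}{d+2}\,\frac{4\pi^2}{|B_1|^{2/d}}\,\rho^{1+2/d},\qquad W(\rho)=\int|\nabla\sqrt\rho|^2,$$
and $|B_1|$ is the volume of the unit ball. We study
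$$R_N(\rho)=\frac1N\Big(T(N\rho)-\int e(N\rho)\Big)$$
as the real parameter $N$ tends to infinity. By dilation, this is the same as considering the slowly varying densities $\rho(N^{-1/d}x)$. Formal computations by Kirzhnits (1957) and Hohenberg and Kohn (1964) for $d=3$, and by Holas, Kozlowski and March (1991) for general $d$, predict the *gradient expansion*
$$\lim_{N\to\infty}R_N(\rho)=\frac{d-2}{3d}\,W(\rho).\tag{1.2}$$
This formula is the starting point of the gradient-corrected kinetic functionals used in practice. We refer to Lewin, Lieb and Seiringer (2023) for a mathematical survey.

The rigorous theory has so far concerned the leading order. After the work of Gottschling and Nam (2018) and Nam (2018), the upper bound of Lewin, Lieb and Seiringer (2020) and the lower bound of Seiringer and Solovej (2023) give
$$\Big|T(\rho)-\int e(\rho)\Big|\le\varepsilon\int e(\rho)+\frac C\varepsilon W(\rho),\qquad 0<\varepsilon\le1.$$
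This yields $R_N=O(N^{1/d})$. To our knowledge, neither (1.2) nor the boundedness of $R_N$ has been established for $d\ge2$. Two long-standing conjectures would imply boundedness:
$$\int e(\rho)\le T(\rho)\le\int e(\rho)+W(\rho).\tag{1.3}$$
The first inequality was conjectured for $d\ge3$ by Lieb and Thirring (1976). The second was proved for $d=1$ by March and Young (1958) and conjectured in higher dimension by Lieb (1980).

Much more is known when the potential is prescribed instead of the density. Precise expansions of eigenvalue sums are given by Helffer and Robert (1990) and Ivrii (1998), and for atoms by Fefferman and Seco (1994). By duality, such results bound $T$ from below. They give no upper bound, because a spectral projection does not have the prescribed density.

### 1.1 On quadratically regularized transport and the Fermi sea

The same obstacle arises in regularized optimal transport. Garriz-Molina, González-Sanz and Mordant (2024) computed the first correction to the quadratically regularized transport cost in three steps.

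1. A truncated paraboloid, whose height is fixed locally by the marginal, is inserted in the dual problem. This gives the lower bound.
2. The associated primal candidate has slightly wrong marginals. They are corrected by a transport map close to the identity.
3. The sharp construction is used only in an interior region, the *glass*. The remaining *frame* is handled by a construction that has merely the right order.

See Cardoso-Perelló, González-Sanz and Nutz (2026) for later developments in that setting.

Problem (1.1) has the same structure, with the paraboloid living in momentum space. Put $h=N^{-1/d}$ and $H=-h^2\Delta-V$. The dual functional contains the trace of the negative part of $H$, whose classical symbol is $(V(x)-|p|^2)_+$. The marginal constraint fixes the height to be
$$V=e'(\rho)=4\pi^2(\rho/|B_1|)^{2/d}.\tag{1.4}$$
The primal candidate is the Fermi sea $1(H<0)$. A diffeomorphism acts unitarily on wave functions, so correcting the density by transport respects the Pauli principle. Such deformations have been used at leading order in density functional theory by Bokanowski and Grébert (1996) and Bokanowski, Grébert and Mauser (2003).

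There is one new difficulty. Closed classical orbits create errors of order $h$ in the density and of order $h^2$ in the energy, and $h^2$ is precisely the order of the gradient term. These are the shell effects of the physics literature (Brack and Bhaduri, 1997).

### 1.2 Assumptions and main results

**Assumption 1.** Let $d\ge2$. The density $\rho$ is smooth and positive on a nonempty open set $\Omega\subset\mathbb R^d$ and vanishes almost everywhere outside it. There is a $1$-Lipschitz function $\ell:\Omega\to(0,1]$ such that:

1. $B(x,\ell(x))\subset\Omega$ for all $x\in\Omega$;
2. $|\partial^\beta\log\rho|\le C_\beta\,\ell^{-|\beta|}$ on $\Omega$ for all $|\beta|\ge1$;
3. $\int_\Omega(\rho^{1+2/d}+\rho\,\ell^{-2})<\infty$.

This covers Gaussians, the profiles $(1-|x|^2)_+^a$ with $a>1$, and, for $d\ge3$, the cusp $e^{-|x|}$ on $\Omega=\mathbb R^d\setminus\{0\}$.

With $V$ as in (1.4), let $\Phi_t$ be the flow of $\dot x=2p$, $\dot p=\nabla V(x)$ on the Fermi surface
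$$\Sigma=\{(x,p):x\in\Omega,\ p\in S_x\},\qquad S_x=\{p:|p|^2=V(x)\}.$$
It preserves the Liouville measure $d\mu=d\mu_x(p)\,dx$, where $d\mu_x=(2\pi)^{-d}\delta(|p|^2-V(x))\,dp$. Let $\tau(x,p)$ be the minimal period of $(x,p)$, with $\tau=\infty$ for nonperiodic points, and let $\omega=2\pi/\tau$. We call $\rho$ *aperiodic* if $\mu(\tau<\infty)=0$. This is the condition of Duistermaat and Guillemin (1975) for the metric $\rho^{2/d}dx^2$.

**Theorem 1.1.** *Let Assumption 1 hold.*

*(i) If $\rho$ is aperiodic, then*
$$\lim_{N\to\infty}R_N(\rho)=\frac{d-2}{3d}\,W(\rho).$$

*(ii) With no condition on the orbits,*
$$\frac{d^2-3d+1}{3d^2}\,W(\rho)\le\liminf_{N\to\infty}R_N(\rho)\le\limsup_{N\to\infty}R_N(\rho)\le\frac{d+1}{3d}\,W(\rho).$$

*(iii) Aperiodicity cannot be omitted in (i). For $d=3$ and $\rho=(6\pi^2)^{-1}(1-|x|^2)_+^{3/2}$, one has $\limsup_N R_N(\rho)\ge\frac5{27}W(\rho)$.*

The lower constant in (ii) is positive exactly when $d\ge3$, and the upper one is always smaller than $1$. Since $W(\rho)>0$, we obtain the following.

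**Corollary 1.2.** *Let Assumption 1 hold and $d\ge3$. There is $N_0(\rho)$ such that both inequalities in (1.3) hold strictly for $N\rho$ whenever $N\ge N_0(\rho)$. The second also holds for $d=2$.*

The threshold depends on $\rho$, so this does not prove (1.3) for all densities. We do not claim that the constants in (ii) are optimal.

The densities $e^{-|x|^b}$, $b\in\{1,2\}$, are aperiodic. Indeed, an orbit with angular momentum $L>0$ is planar, and $s=\log|x|$ satisfies $(ds/d\theta)^2=|x|^2V/L^2-1$ as a function of the polar angle. The angle between consecutive pericentres is analytic in $L$. It tends to $2\pi/\sqrt b$ at the circular orbit and to $\pi$ as $L\to0$. Hence it is a rational multiple of $\pi$ for only countably many $L$.

The proof follows the three steps of Section 1.1, with two additions. First, Fenchel's theorem on the total curvature of closed curves bounds the shell effects by a multiple of $W(\rho)$. Second, we perturb $V$ by $h\alpha w(x)$ with a random amplitude $\alpha$. This shifts the phase of a closed orbit by $\alpha\oint w\,dt$, and a suitable law for $\alpha$ cancels its contribution.

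Section 2 collects the notation and the spectral estimates. Section 3 proves the lower bound in the glass. Section 4 proves the upper bound, treats the frame and assembles the pieces.

## 2 Notation and auxiliary results

We write $D=-i\nabla$, $\lambda_-=\max(-\lambda,0)$ and $\hat f(t)=\int f(\lambda)e^{-it\lambda}d\lambda$. The space $C_b^\infty$ consists of the functions that are bounded together with all their derivatives. Put
$$P(v)=(2\pi)^{-d}\int(v-|p|^2)_+\,dp,\qquad g=P''(V)=\mu_x(S_x),\qquad Q=\tfrac16P''(V)\Delta V+\tfrac1{12}P'''(V)|\nabla V|^2.$$
Direct computation gives
$$P'(V)=\rho,\qquad P(V)=V\rho-e(\rho),\qquad g\,\frac{|\nabla V|^2}{V}=\frac8d|\nabla\sqrt\rho|^2.\tag{2.1}$$
Also $P'''(V)|\nabla V|^2=\frac{4(d-2)}d|\nabla\sqrt\rho|^2$. For real $\chi\in C_c^\infty(\Omega)$, integration by parts therefore yields
$$\mathcal G(\chi):=-\int\chi^2Q=\frac{d-2}{3d}\int\chi^2|\nabla\sqrt\rho|^2+\frac16\int\nabla\chi^2\cdot\nabla\rho.\tag{2.2}$$

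The localized version of our problem is
$$I_h(\chi,\rho)=\inf_\Gamma\ h^{d+2}\operatorname{Tr}(-\Delta)\chi\Gamma\chi-\int\chi^2e(\rho),$$
where $0\le\Gamma\le1$ and $\chi\Gamma\chi$ has density $h^{-d}\chi^2\rho$. It depends only on the restriction of $\rho$ to $\operatorname{supp}\chi$. We may therefore replace $\rho$ by a *model density*, meaning a positive function on $\mathbb R^d$ with $\log\rho\in C_b^\infty$. A family of models is *bounded* if $\log\rho$ is bounded in every $C^k$.

In the rest of this section, $\rho$ is a model and $H=-h^2\Delta-V$. If $a(p)$ and $b(p)$ are sums of polynomials and Schwartz functions, we write
$$\langle a|K|b\rangle(x)=h^d\big(a(hD)K\bar b(hD)\big)(x,x),\qquad [a,f,b]=h^{-1}\langle a|f(H/h)|b\rangle.$$

### 2.1 Semiclassical background

We use three standard results; see Robert (1987), Dimassi and Sjöstrand (1999) and Zworski (2012). Their constants involve finitely many derivatives of $V$, so they are uniform in $x$ and over bounded families.

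**(S1) Functional calculus.** For $u\in C_c^\infty(\mathbb R)$, the operator $u(H)$ is $h$-pseudodifferential. Its Weyl symbol decays rapidly in $p$ and equals, with all derivatives,
$$u+h^2\Big(\tfrac14\Delta V\,u''-\tfrac1{12}\big(|\nabla V|^2-2p\cdot\nabla^2V\,p\big)u'''\Big)+O(h^3),$$
where $u$ and its derivatives are evaluated at $|p|^2-V(x)$.

**(S2) Short-time parametrix.** For $\psi\in C_c^\infty(\mathbb R)$ there is $t_0>0$ such that, for $|t|\le t_0$ and with all $x$-derivatives,
$$\langle a|\psi(H)e^{-itH/h}|b\rangle(x)=\int e^{i(\varphi(t,x,p)-x\cdot p)/h}\beta(t,x,p;h)\,dp+O(h^\infty).$$
Here $\partial_t\varphi+|\nabla_x\varphi|^2=V$ and $\varphi(0,x,p)=x\cdot p$. The amplitude $\beta$ is smooth and has a full expansion in powers of $h$. For small $t_0$, it is supported where $|p|^2-V(x)$ is close to $\operatorname{supp}\psi$.

**(S3) Egorov's theorem.** Let $c(x,p)\in C_b^\infty$. For bounded $t$, the operator $e^{itH/h}\operatorname{Op}(c)e^{-itH/h}$ is $h$-pseudodifferential with principal symbol $c\circ\Phi_t$. All terms of its symbol expansion are smooth in $t$ and supported in $\Phi_{-t}(\operatorname{supp}c)$.

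We also need the theorem of Fenchel (1929), in the form of Borsuk (1947): a regular closed curve in $\mathbb R^d$ has total curvature at least $2\pi$. On $\Sigma$, the unit tangent $\mathbf n=p/|p|$ satisfies $|\dot{\mathbf n}|=|\nabla V-(\mathbf n\cdot\nabla V)\mathbf n|/\sqrt V$. Thus every closed orbit obeys
$$2\pi\le\int_0^\tau|\dot{\mathbf n}|\,dt\le\int_0^\tau\frac{|\nabla V|}{\sqrt V}\,dt.\tag{2.3}$$
In particular, the periods of a model are bounded below.

### 2.2 Properties of the spectral integrals

The first lemma is classical, and we prove it in the form needed here. Given $t_0$, fix a real even $k_0$ with $\hat k_0\in C_c^\infty(-t_0,t_0)$ and $\hat k_0=1$ on $[-t_0/2,t_0/2]$. Put $F_0=\lambda_-*k_0$ and $G_0=-F_0'$.

**Lemma 2.1.** *There is $t_0>0$, smaller than all periods, such that the following hold uniformly in $x$ and over a given bounded family of models.*

*1. We have*
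$$\langle1|hF_0(H/h)|1\rangle=P(V)+h^2Q+O(h^3),$$
$$\langle1|G_0(H/h)|1\rangle=P'(V)+O(h^2)\ \text{ in }C^1,\qquad \langle p_i|G_0(H/h)|p_j\rangle=\tfrac1de(\rho)\delta_{ij}+O(h).$$

*2. For Schwartz $f$ and $h\le1$, the bracket $[a,f,b]$ is bounded in terms of finitely many seminorms of $a,f,b$. With $\|f\|_*=\sum_{n\in\mathbb Z}\sup_{[n,n+1]}|f|$,*
$$\limsup_{h\to0}|[a,f,b]|\le C\|f\|_*\|a\|_{L^2(\mu_x)}\|b\|_{L^2(\mu_x)}.\tag{2.4}$$
*If $\operatorname{supp}\hat f\subset[-t_0/2,t_0/2]$, then $[a,f,b]\to\hat f(0)\int a\bar b\,d\mu_x$.*

*Proof.* Define a measure $\nu$ by $\int u\,d\nu=\langle a|u(H)|b\rangle(x)$. It is supported in $[-\sup V,\infty)$. Elliptic regularity and Sobolev embedding give $|\nu|((-\infty,\lambda])\le C(1+|\lambda|)^M$. By (S1), for $u\in C_c^\infty$,
$$\int u\,d\nu=\langle c_0+hc_1+h^2c_2,u\rangle+O(h^3),\qquad\langle c_0,u\rangle=(2\pi)^{-d}\int a\bar b\,u(|p|^2-V)\,dp,\tag{2.5}$$
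where the $c_j$ are distributions in $\lambda$. Suppose $a=b=1$, and put $P_u(v)=(2\pi)^{-d}\int u(|p|^2-v)\,dp$. Integrating the symbol in (S1) over $p$ gives $c_1=0$ and
$$\langle c_2,u\rangle=\tfrac16P_u''(V)\Delta V+\tfrac1{12}P_u'''(V)|\nabla V|^2.$$

Let $k_{0,h}=h^{-1}k_0(\cdot/h)$ and $n_h=\nu*k_{0,h}$. Apply (S2) with $\psi=1$ near $0$ and $\operatorname{supp}\psi\subset\{|\lambda|<\frac12\inf V\}$. The phase is $-tq(t,x,p)$, where $q(0,x,p)=|p|^2-V(x)$. For small $t_0$, we can use $q$ as the radial variable on the support of $\beta$. For $\lambda$ near $0$, this gives
$$n_h(\lambda)=\frac1{2\pi h}\iint\hat k_0(t)\,e^{it(\lambda-q)/h}\tilde\beta(t,x,q;h)\,dq\,dt+O(h^\infty),$$
with a smooth amplitude that is compactly supported in $q$. Stationary phase in $(t,q)$ expands $n_h$ in powers of $h$, with smooth coefficients. All moments of $k_0$ of positive order vanish, so testing against smooth functions identifies these coefficients with those of (2.5). Hence
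$$n_h=c_0+hc_1+h^2c_2+O(h^3)\quad\text{near }\lambda=0.\tag{2.6}$$
The expansions (2.5) and (2.6) may be differentiated in $x$.

*Proof of 1.* Split $u=\lambda_-$ or $u=1_{(-\infty,0)}$ into a part supported near $0$ and a smooth part. Apply (2.6) to the first and (2.5) to the second. We obtain $\int u*k_{0,h}\,d\nu=\langle c_0+hc_1+h^2c_2,u\rangle+O(h^3)$, which gives the three formulas.

*Proof of 2.* If $\operatorname{supp}\hat f\subset[-t_0/2,t_0/2]$, then $f=f*k_0$ and $[a,f,b]=\int f(s)n_h(hs)\,ds$. By (2.6) and the polynomial bound on $\nu$, we have $|n_h(hs)|\le C(1+|s|)^{M+1}$. The bound and the limit follow by dominated convergence.

For general $f$, fix a Schwartz function $k_1\ge1_{[0,1]}$ with $\operatorname{supp}\hat k_1\subset[-t_0/2,t_0/2]$. Then $|f|\le f_1:=\sum_n(\sup_{[n,n+1]}|f|)\,k_1(\cdot-n)$. Cauchy–Schwarz gives $|[a,f,b]|^2\le[a,f_1,a]\,[b,f_1,b]$, and the previous case applies. ∎

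Call $x$ *good* if, for $\mu_x$-almost every $p$, the relation $\Phi_t(x,p)=(x,p')$ implies $p'=p$.

**Lemma 2.2.** *Almost every $x$ is good.*

*Proof.* Suppose that $x(s)=x(s')$ and $p(s)\ne p(s')$ along an orbit in $\Sigma$. The two momenta have the same length. If they were opposite, time reversal would give $p(\frac{s+s'}2)=0$, which is impossible because $V>0$. So they are linearly independent, and $(s,s')$ is an isolated solution of $x(s)=x(s')$. Each orbit therefore meets the exceptional set at countably many times. By Fubini's theorem and the invariance of $\mu$, this set is $\mu$-null. ∎

For real $w\in C_b^\infty(\mathbb R^d)$ and $\alpha\in\mathbb R$, let $H_\alpha=H-h\alpha w$, and let $[a,f,b]_\alpha$ be the corresponding bracket. At periodic points put
$$\Theta(x,p)=\int_0^{\tau}w(x(t))\,dt.$$
The next lemma is a soft form of Safarov's description of periodic contributions to the spectral function; see Safarov and Vassiliev (1997), Petkov and Popov (1998) and Sogge and Zelditch (2002). The phase shift by $\alpha\Theta$ goes back to Weinstein (1977).

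**Lemma 2.3.** *Let $x$ be good. Every sequence $h\to0$ has a subsequence along which, for all $\alpha,a,b$ and all $f$ with $\hat f\in C_c^\infty$,*
$$[a,f,b]_\alpha\to\int_{S_x}a\bar b\Big(\hat f(0)+1_{\tau<\infty}\sum_{j\ne0}\hat f(j\tau)\,\xi_j\,e^{-ij\alpha\Theta}\Big)d\mu_x.\tag{2.7}$$
*Here, for each $p$, the $\xi_j=\xi_j(p)$ are the Fourier coefficients of a probability measure on the circle.*

*Proof.* *Step 1: $\alpha=0$.* By (2.4) and a diagonal argument, $[a,f,b]$ converges along a subsequence for all $a,b$ and all Schwartz $f$. The limit $m(f)(a,b)$ is a sesquilinear form on $L^2(\mu_x)$. Its norm is at most $C\|f\|_*$, and it is nonnegative when $f\ge0$.

Let $\hat f\in C_c^\infty$ and $a,b\in C^\infty(S_x)$. Suppose first that $\Phi_t(x,p)\ne(x,p')$ for all $t\in\operatorname{supp}\hat f$, $p\in\operatorname{supp}a$ and $p'\in\operatorname{supp}b$. Extend $a$ and $b$ to functions supported in small neighbourhoods of these supports. The functions $\bar a(hD)\delta_x$ and $\bar b(hD)\delta_x$ have $L^2$ norm $O(h^{-d/2})$ and are microlocalized in $\{x\}\times\operatorname{supp}a$ and $\{x\}\times\operatorname{supp}b$. Since $f(H/h)=\frac1{2\pi}\int\hat f(t)e^{itH/h}dt$, (S3) gives $m(f)(a,b)=0$.

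The same conclusion holds under the weaker hypothesis
$$\Phi_t(x,p)\ne(x,p)\quad\text{for all }t\in\operatorname{supp}\hat f,\ p\in\operatorname{supp}a\cap\operatorname{supp}b.\tag{2.8}$$
Indeed, the set of $p\in\operatorname{supp}a$ that violate the stronger hypothesis is compact, and it is null because $x$ is good. We can cut $a$ off near this set with an arbitrarily small change in $L^2(\mu_x)$.

In particular, $m(f)(a,b)=0$ when $a$ and $b$ have disjoint supports. By density, this holds for all Schwartz $f$. So $m(f)$ commutes with multiplication by indicator functions and is itself multiplication by a bounded function $m_p(f)$. Using countable dense families of functions $f$, we see that for almost every $p$:

- $m_p$ is a positive measure on $\mathbb R$ with $|m_p(f)|\le C\|f\|_*$;
- its Fourier transform is supported in $\tau\mathbb Z$, or in $\{0\}$ if $\tau=\infty$, by (2.8);
- near $t=0$, this transform equals that of Lebesgue measure, by Lemma 2.1.

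If $\tau=\infty$, then $m_p$ is Lebesgue measure. Otherwise, for $\hat f\in C_c^\infty$, the function $m_p*f$ is bounded and has finite spectrum contained in $\tau\mathbb Z$, so it is $\omega$-periodic. Hence $m_p$ is $\omega$-periodic with mean one. Poisson summation gives (2.7).

*Step 2: general $\alpha$.* The bound (2.4) also holds for $H_\alpha$, so we may assume $a,b\in C_c^\infty$. The unitary $Y(t)=e^{itH_\alpha/h}e^{-itH/h}$ solves
$$Y'=-i\alpha\,Y\,e^{itH/h}we^{-itH/h},\qquad Y(0)=1.$$
By (S3), we can solve this equation at the level of symbols to two orders and bound the remainder by Duhamel's formula. In the standard quantization, for bounded $t$,
$$a(hD)Y(t)=\operatorname{Op}(a\,y_t+h\,z_t)+O_{L^2\to L^2}(h^2),\qquad y_t=\exp\Big(-i\alpha\int_0^tw\circ\Phi_s\,ds\Big),$$
where $z_t$ is smooth in $t$ and compactly supported in $p$. The remainder contributes $O(h)$ to the bracket. In the other terms the position argument can be frozen at $x$, since we evaluate a kernel at $(x,x)$.

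Expanding in a Fourier series in $t$, write
$$\hat f(t)\,a(p)\,y_t(x,p)=\sum_n\hat f_n(t)\,a_n(p).$$
Here the $f_n$ are translates of one function with smooth compactly supported Fourier transform, and the $a_n$ decrease rapidly in the Schwartz space. Do the same for $z_t$. Lemma 2.1 then gives $[a,f,b]_\alpha=\sum_n[a_n,f_n,b]+O(h)$, with a series converging uniformly in $h$. Apply Step 1 to each term and use $y_{j\tau}=e^{-ij\alpha\Theta}$. ∎

### 2.3 Smoothing and averaging

Fix $\varepsilon\in(0,1)$. There is an even Schwartz probability density $\kappa$ with
$$\hat\kappa\in C_c^\infty(-2\pi,2\pi),\qquad\int\alpha^2\kappa(\alpha)\,d\alpha\le\tfrac14+\varepsilon.$$
To construct it, normalize $\phi^2$, where $\hat\phi\in C_c^\infty(-\pi,\pi)$ is real, even and close to $\cos(t/2)$ in $H^1(-\pi,\pi)$.

Let $k=\varepsilon^{-1}\kappa(\cdot/\varepsilon)$, whose variance is $\varsigma^2\le2\varepsilon^2$. Define
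$$F=\lambda_-*k,\qquad G=-F',\qquad f=F-F_0,\qquad\tilde f=F+\lambda G.$$
Then $F\ge\lambda_-$ by Jensen's inequality, and $0\le G\le1$. Since $f''=k-k_0$ and $\tilde f'=-\lambda k$, both $f$ and $\tilde f$ have Fourier transforms in $C_c^\infty$. Moreover,
$$\int f=\frac{\varsigma^2}2,\qquad\int\tilde f=\varsigma^2,\qquad\hat f(t)=-\frac{\hat k(t)}{t^2}\quad(|t|\ge t_0).\tag{2.9}$$

We write $\mathbb E$ for the average over $\alpha$ with density $\kappa$, where $\alpha$ is replaced by $0$ if $|\alpha|>h^{-1/2}$. For small $h$, the potentials $V+h\alpha w$ then form a bounded family, so Lemma 2.1 applies uniformly. By dominated convergence, (2.7) may be averaged against $1$ or $\alpha$. The factor $e^{-ij\alpha\Theta}$ becomes $\hat\kappa(j\Theta)$ or $i\hat\kappa'(j\Theta)$. **Both vanish when $\Theta\ge2\pi$ and $j\neq0$.**

Finally, passing to a model may create closed orbits that the original density does not have. We remove them as follows. Let $\rho$ satisfy Assumption 1 and let $\chi\in C_c^\infty(\Omega)$. Choose an open set $\Omega'$ with $\operatorname{supp}\chi\subset\Omega'\Subset\Omega$, and a model that agrees with $\rho$ on $\Omega'$. Take $\theta\in C_c^\infty(\Omega';[0,1])$ equal to $1$ near $\operatorname{supp}\chi$, and put $w_0=L(1-\theta)$.

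The speeds of the model are bounded above and its periods are bounded below. So a closed orbit not contained in $\Omega'$ spends a time at least $c>0$ per period outside $\operatorname{supp}\theta$. With $L=2\pi/c$, we obtain:

> **(2.10)** The function $w_0$ vanishes near $\operatorname{supp}\chi$. For $w=w_0$, every closed orbit of the model either has $\Theta\ge2\pi$ or is a closed orbit of the original density.

## 3 Lower bound

**Lemma 3.1.** *Let Assumption 1 hold and $\chi\in C_c^\infty(\Omega)$. Then*
$$\liminf_{h\to0}h^{-2}I_h(\chi,\rho)\ge\mathcal G(\chi)-\frac1{24}\int_\Sigma\chi^2\omega^2\,d\mu.$$

*Proof.* Use the model and the function $w=w_0$ from (2.10). Let $\Gamma$ be a competitor for $I_h$. Since $H_\alpha=H$ near $\operatorname{supp}\chi$ and $0\le\Gamma\le1$,
$$h^{d+2}\operatorname{Tr}(-\Delta)\chi\Gamma\chi-\int\chi^2V\rho=h^d\operatorname{Tr}H_\alpha\chi\Gamma\chi\ge-h^d\operatorname{Tr}\chi(H_\alpha)_-\chi.$$
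Now use $(H_\alpha)_-\le hF(H_\alpha/h)$ and $F=F_0+f$. By Lemma 2.1, (2.1) and (2.2), the leading terms cancel. Averaging over $\alpha$ leaves
$$h^{-2}I_h(\chi,\rho)\ge\mathcal G(\chi)-\int\chi^2\,\mathbb E[1,f,1]_\alpha\,dx-O(h).\tag{3.1}$$

Fix a good $x\in\operatorname{supp}\chi$. By Lemma 2.3 and (2.9), every subsequential limit of $\mathbb E[1,f,1]_\alpha$ has the form
$$\frac{\varsigma^2}2g-\int_{\{\tau<\infty\}}\frac1{\tau^2}\sum_{j\ne0}\frac{\xi_j\,\hat k(j\tau)\,\hat\kappa(j\Theta)}{j^2}\,d\mu_x.$$
By (2.10), only closed orbits of the original density contribute. The numerator is a product of Fourier coefficients of probability measures on the circle, so it is the $j$-th coefficient of such a measure. Since $\sum_{j\ne0}j^{-2}e^{ijs}\ge-\pi^2/6$ for all real $s$,
$$\limsup_{h\to0}\mathbb E[1,f,1]_\alpha\le\frac{\varsigma^2}2g+\frac1{24}\int_{S_x}\omega^2\,d\mu_x.$$
The brackets are uniformly bounded, so Fatou's lemma applies in (3.1). Letting $\varepsilon\to0$ concludes the proof. ∎

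**Lemma 3.2.** *Under Assumption 1, $\displaystyle\int_\Sigma\omega^2\,d\mu\le\frac{8(d-1)}{d^2}W(\rho)$.*

*Proof.* By (2.3) and Cauchy–Schwarz, $\omega^2\le\tau^{-1}\int_0^\tau|\dot{\mathbf n}|^2dt$ on each closed orbit. Integrating and using the invariance of $\mu$ and $\tau$ gives
$$\int_\Sigma\omega^2\,d\mu\le\int_\Sigma|\dot{\mathbf n}|^2\,d\mu=\frac{d-1}d\int g\,\frac{|\nabla V|^2}V.$$
The result follows from (2.1). ∎

*Proof of Theorem 1.1(iii).* Here $V=1-|x|^2$ on the unit ball, and Assumption 1 holds with $\ell=1-|x|$. Elementary integration gives $\int P(V)=1/192$ and $W(\rho)=9/32$.

Take $H=-h^2\Delta+|x|^2-1$ on $\mathbb R^3$, with $h=1/(2n+3)$. Its eigenvalues are $2h(j-n)$, with multiplicities $\binom{j+2}2$ for $j\ge0$. Hence
$$h^3\operatorname{Tr}H_-=2h^4\binom{n+3}4=\frac{(1-h^2)(1-9h^2)}{192}.$$
Since $\operatorname{Tr}H\gamma\ge-\operatorname{Tr}H_-$ whenever $0\le\gamma\le1$, we obtain
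$$R_N(\rho)\ge h^{-2}\Big(\frac1{192}-h^3\operatorname{Tr}H_-\Big)\longrightarrow\frac5{96}=\frac5{27}W(\rho).\qquad∎$$

## 4 Upper bound

We first show that transport corrects the density at a small cost. We then apply this in the glass and in the frame, and glue the resulting states.

### 4.1 Correcting the density by transport

**Lemma 4.1.** *Let $\rho$ be a model, $\mathbb B$ an open ball and $\chi\in C_c^\infty(\mathbb B)$. Let $0\le\Gamma\le1$ have a real smooth kernel, and put*
$$\varrho=\langle1|\Gamma|1\rangle,\qquad\sigma_{ij}=\langle p_i|\Gamma|p_j\rangle,\qquad r=\varrho-\rho,\qquad\delta=h^{-1}\|r\|_{L^2(\mathbb B)}+\|\nabla r\|_{L^2(\mathbb B)}.$$
*Assume that*
$$|r|+h|\nabla r|+\big|\sigma-\tfrac1de(\rho)\mathrm{Id}\big|\le Mh\quad\text{on }\mathbb B.\tag{4.1}$$
*Then, for $h\le h_0$,*
$$I_h(\chi,\rho)\le\int\chi^2\big(\langle1|H\Gamma|1\rangle+P(V)\big)+h^2\int\rho|\nabla\chi|^2+Ch^2\delta.$$
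*The constants $C,h_0$ depend only on $M$, $\mathbb B$, $\operatorname{dist}(\operatorname{supp}\chi,\partial\mathbb B)$ and bounds for $\chi$, $\log\rho$ and their derivatives.*

*Proof.* *Step 1: the map.* We use the method of Moser (1965). Choose $\theta_1,\theta_2\in C_c^\infty(\mathbb B)$ with $\theta_1=1$ near $\operatorname{supp}\chi$ and $\theta_2=1$ near $\operatorname{supp}\theta_1$. Let $\mathcal N$ be the fundamental solution of $\Delta$, and put
$$v=\theta_2\,\nabla\mathcal N*(\theta_1r).$$
Then $\operatorname{div}v=r$ near $\operatorname{supp}\chi$. By (4.1), $\|\theta_1r\|_{C^{0,1/2}}\le Ch^{1/2}$. The Schauder and $L^2$ estimates give
$$|v|+|\operatorname{div}v|+h|\nabla\operatorname{div}v|\le Ch,\qquad|\nabla v|\le Ch^{1/2},\qquad\|v\|_{H^1}\le Ch\delta.$$

For $s\in[0,1]$ and small $h$, the densities $\varrho_s=\varrho-s\operatorname{div}v$ are bounded below on $\mathbb B$ and have bounded gradients. They solve the continuity equation with velocity $v/\varrho_s$. Let $\Psi$ be the inverse of the time-one flow of this velocity. It is a smooth diffeomorphism, equal to the identity outside $\mathbb B$. With $J=\det\nabla\Psi$ and $A=\nabla\Psi-\mathrm{Id}$,
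$$J\,\varrho\circ\Psi=\rho\quad\text{near }\operatorname{supp}\chi.\tag{4.2}$$
Grönwall's lemma and a change of variables give
$$\|A\|_\infty\le Ch^{1/2},\qquad\|A\|_{L^2}+\|\Psi-\mathrm{id}\|_{L^2}+\|\Psi^{-1}-\mathrm{id}\|_{L^2}\le Ch\delta.$$
Differentiating (4.2), we find on $\operatorname{supp}\chi$ that
$$|\nabla\log J|\le C\big(|\Psi-\mathrm{id}|+|A|+|r|\circ\Psi+|\nabla r|\circ\Psi\big).$$
So $\nabla\log J$ is bounded there, and its $L^2(\operatorname{supp}\chi)$ norm is at most $C\delta$.

*Step 2: the transported state.* The operator $U\phi=J^{1/2}\phi\circ\Psi$ is unitary. By (4.2), $\Gamma'=U\Gamma U^*$ is a competitor for $I_h$. Let $\sigma'$ be its tensor. On $\operatorname{supp}\chi$, the chain rule gives
$$\operatorname{tr}\sigma'=J\operatorname{tr}\big(\nabla\Psi^{\mathsf T}(\sigma\circ\Psi)\nabla\Psi\big)+O(h^2|\nabla\log J|).$$
Write $\sigma=\frac1de(\varrho)\mathrm{Id}+\mathsf s$, so that $|\mathsf s|\le Ch$. We have
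$$\tfrac1d\operatorname{tr}(\nabla\Psi^{\mathsf T}\nabla\Psi)=J^{2/d}+O(|A|^2),\qquad J^{1+2/d}e(\varrho\circ\Psi)=e(\rho).$$
The first identity says that the anisotropic part of the deformation has no first-order cost. It follows that
$$\operatorname{tr}\sigma'-e(\rho)=J\,(\operatorname{tr}\mathsf s)\circ\Psi+O\big(|A|^2+h|A|+h^2|\nabla\log J|\big).$$
Integrate against $\chi^2$ and change variables in the first term. Replacing $\chi^2\circ\Psi^{-1}$ by $\chi^2$ costs $O(h^2\delta)$. Since $\delta\le C$, we obtain
$$\int\chi^2\big(\operatorname{tr}\sigma'-e(\rho)\big)\le\int\chi^2\big(\operatorname{tr}\sigma-e(\varrho)\big)+Ch^2\delta.\tag{4.3}$$

*Step 3: conclusion.* Convexity gives $e(\varrho)\ge V\varrho-P(V)$. We also have the identities
$$\operatorname{tr}\sigma-V\varrho=\langle1|H\Gamma|1\rangle+\frac{h^2}2\Delta\varrho,$$
$$h^{d+2}\operatorname{Tr}(-\Delta)\chi\Gamma'\chi=\int\chi^2\operatorname{tr}\sigma'+h^2\int\Big(\tfrac12\nabla\chi^2\cdot\nabla\rho+\rho|\nabla\chi|^2\Big).$$
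Combine these with (4.3). After an integration by parts, the terms containing $\Delta\varrho$ and $\nabla\rho$ add up to $-\frac{h^2}2\int\nabla\chi^2\cdot\nabla r=O(h^2\delta)$. ∎

### 4.2 Feasible state for the glass

**Lemma 4.2.** *Let $\rho$ be a model and $\chi\in C_c^\infty(\mathbb R^d)$. Let $w\in C_b^\infty$ satisfy $\Theta\ge2\pi$ at $\mu$-almost every periodic point. Then*
$$\limsup_{h\to0}h^{-2}I_h(\chi,\rho)\le\mathcal G(\chi)+\int\rho|\nabla\chi|^2+\frac18\int\chi^2g\,w^2.$$

*Proof.* We apply Lemma 4.1 to
$$\Gamma=\mathbb E\,G(H_\alpha/h).$$
This operator satisfies $0\le\Gamma\le1$, and its kernel is real and smooth. Recall that $G=G_0-f'$ and $\mathbb E\alpha=0$. For any smooth kernel,
$$h\nabla\langle1|K|1\rangle=i\big(\langle p|K|1\rangle-\langle1|K|p\rangle\big).$$
Lemma 2.1 therefore yields (4.1), together with
$$\frac rh=-\mathbb E[1,f',1]_\alpha+O(h),\qquad\nabla r=-i\,\mathbb E\big([p,f',1]_\alpha-[1,f',p]_\alpha\big)+O(h).$$
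By Lemma 2.3, these averaged brackets tend to $0$ at almost every $x$. Indeed, $\widehat{f'}(0)=0$, and all periodic terms vanish because $\Theta\ge2\pi$. Dominated convergence gives $\delta\to0$.

For the energy, use $H=H_\alpha+h\alpha w$ and $\lambda G=-F_0+\tilde f-f$. With $\eta=h\alpha w$, Taylor's formula gives
$$-P(V+\eta)+\eta P'(V+\eta)=-P(V)+\tfrac12g\,\eta^2+O(|\eta|^3).$$
Hence Lemma 2.1 implies
$$\frac{\langle1|H\Gamma|1\rangle+P(V)}{h^2}=-Q+\tfrac12g\,w^2\,\mathbb E\alpha^2+\mathbb E\Big([1,\tilde f-f,1]_\alpha-\alpha w\,[1,f',1]_\alpha\Big)+O(h).\tag{4.4}$$
The last expectation is uniformly bounded. Its periodic terms again vanish in the limit, so by (2.9) it converges to $\frac12\varsigma^2g$ almost everywhere. Insert (4.4) in Lemma 4.1 and use $\mathbb E\alpha^2\le\frac14+\varepsilon$. Let $h\to0$ and then $\varepsilon\to0$. ∎

### 4.3 Valid states for the frame

**Lemma 4.3.** *Let $\rho$ range over a bounded family of models, and let $\chi$ range over a family bounded in every $C^k$ and supported in $B(0,1/4)$. Then $|I_h(\chi,\rho)|\le Ch^2$ for all $h>0$.*

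*Proof.* Take $w=0$ and $\varepsilon=1/2$. The estimates (3.1), (4.1) and (4.4) use only Lemma 2.1, so they hold uniformly over the family. All brackets in them are bounded, and so is $\delta$. With Lemma 4.1, this proves the claim for $h\le h_0$.

For $h>h_0$, the bound $I_h\ge-\int\chi^2e(\rho)\ge-Ch^2$ is immediate. For the upper bound, let $m=(\rho/\sup\rho)^{1/2}\le1$ and take
$$\Gamma=m\,1\big(|hD|^2\le\sup V\big)\,m.$$
This is a competitor, and
$$h^{d+2}\operatorname{Tr}(-\Delta)\chi\Gamma\chi=e(\sup\rho)\int\chi^2m^2+h^2\int|\nabla(\chi\sqrt\rho)|^2\le Ch^2.\qquad∎$$

### 4.4 General case

We now prove parts (i) and (ii) of Theorem 1.1. The frame is decomposed into balls of varying size, as in the multiscale analysis of Ivrii and Sigal (1993).

*The partition.* Choose a maximal family of disjoint balls $B(x_j,\ell_j/20)$, $j\ge1$, where $x_j\in\Omega$ and $\ell_j=\ell(x_j)$. Since $\ell$ is $1$-Lipschitz, the balls $B(x_j,\ell_j/8)$ cover $\Omega$. The balls $B_j=B(x_j,\ell_j/2)$ are locally finite in $\Omega$ and have bounded overlap. On $B_j$, the functions $\ell$ and $\rho$ are comparable to $\ell_j$ and $\rho_j=\rho(x_j)$. Consequently,
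$$\varepsilon_n:=\sum_{j>n}\rho_j\ell_j^{d-2}\longrightarrow0\quad\text{as }n\to\infty.$$

Fix $\zeta\in C_c^\infty(B(0,1/4);[0,1])$ equal to $1$ on $B(0,1/8)$, and let $\zeta_j=\zeta((\cdot-x_j)/\ell_j)$. Given $n$, set
$$\zeta_0=\sum_{j\le n}\zeta_j,\qquad\chi_j=\zeta_j\Big(\zeta_0^2+\sum_{i>n}\zeta_i^2\Big)^{-1/2}\quad\text{for }j=0\text{ and }j>n.$$
Then $\sum_j\chi_j^2=1$ on $\Omega$, and $|\partial^\beta\chi_j|\le C_\beta\ell^{-|\beta|}$ uniformly in $j$ and $n$. The function $\chi_0\in C_c^\infty(\Omega)$ describes the glass, and the others describe the frame. Since $\chi_0=1$ on $\Omega\setminus\bigcup_{j>n}B_j$,
$$\sum_j\int\rho|\nabla\chi_j|^2\le C\varepsilon_n,\qquad\Big|\mathcal G(\chi_0)-\frac{d-2}{3d}W(\rho)\Big|\le C\varepsilon_n.\tag{4.5}$$
In particular, $\chi_0\sqrt\rho\to\sqrt\rho$ in $H^1(\mathbb R^d)$, so $0<W(\rho)<\infty$.

*The frame.* For $j>n$, rescale by $x=x_j+\ell_jy$ and divide the density by $\rho_j$. This gives
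$$I_h(\chi_j,\rho)=\ell_j^d\rho_j^{1+2/d}\,I_{h_j}(\check\chi_j,\check\rho_j),\qquad h_j=\frac h{\ell_j\rho_j^{1/d}}.$$
By Assumption 1, cutting off $\log\check\rho_j$ between the radii $1/4$ and $1/2$ produces a bounded family of models. Lemma 4.3 yields
$$\sum_{j>n}|I_h(\chi_j,\rho)|\le Ch^2\varepsilon_n\quad\text{for all }h>0.\tag{4.6}$$

*Gluing.* If $\Gamma_j$ is a competitor for $I_h(\chi_j,\rho)$ for each $j$, then $\gamma=\sum_j\chi_j\Gamma_j\chi_j$ satisfies $0\le\gamma\le1$ and has density exactly $N\rho$. Conversely, any $\gamma$ admissible for $T(N\rho)$ is a competitor for every $I_h(\chi_j,\rho)$. It satisfies the IMS localization formula
$$\sum_j\operatorname{Tr}(-\Delta)\chi_j\gamma\chi_j=\operatorname{Tr}(-\Delta)\gamma+N\sum_j\int\rho|\nabla\chi_j|^2.$$
Together with (4.5) and (4.6), these two observations give
$$\big|R_N(\rho)-h^{-2}I_h(\chi_0,\rho)\big|\le C\varepsilon_n,\tag{4.7}$$
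with $C$ independent of $N$ and $n$.

*The lower bounds.* Apply Lemma 3.1 to $\chi_0$ in (4.7) and let $n\to\infty$. We obtain
$$\liminf_{N\to\infty}R_N(\rho)\ge\frac{d-2}{3d}W(\rho)-\frac1{24}\int_\Sigma\omega^2\,d\mu.$$
The last integral vanishes if $\rho$ is aperiodic, which gives the lower bound in (i). In general, Lemma 3.2 gives the constant $\frac{d-2}{3d}-\frac{d-1}{3d^2}=\frac{d^2-3d+1}{3d^2}$ in (ii).

*The upper bounds.* If $\rho$ is aperiodic, take the model and the function $w=w_0$ from (2.10), with $\chi=\chi_0$. The hypothesis of Lemma 4.2 holds, and $\chi_0w=0$. Letting $n\to\infty$ in (4.5) and (4.7) completes the proof of (i).

In general, take any model that agrees with $\rho$ near $\operatorname{supp}\chi_0$. With its potential $V$, set $w=(|\nabla V|^2/V+\eta)^{1/2}$ for $\eta>0$. By (2.3), every closed orbit of the model has $\Theta\ge2\pi$. By (2.1), as $\eta\to0$,
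$$\frac18\int\chi_0^2\,g\,w^2\longrightarrow\frac1d\int\chi_0^2|\nabla\sqrt\rho|^2\le\frac1dW(\rho).$$
Lemma 4.2, (4.5) and (4.7) now give the upper constant $\frac{d-2}{3d}+\frac1d=\frac{d+1}{3d}$ in (ii). This completes the proof of Theorem 1.1. ∎
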